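\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pos}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\IW}{\mathrm{IW}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\oP}{o_{\Prob}(1)}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Matrix polymers and the extended directed landscape}
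\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the space-time scaling limit of the inverse Wishart polymer, the analogue on positive definite matrices of the log-gamma polymer, for every matrix dimension and for general initial data.
The logarithm of the product of the $k$ largest eigenvalues converges, jointly in $k$, space and time, to a last passage value of $k$ disjoint paths in a single directed landscape.
More generally, the mixed discriminants of the matrices evolve in the limit by a closed variational formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and literature}

Let $\pos_d$ be the cone of $d\times d$ positive definite real symmetric matrices.
Arista, Bisi and O'Connell~\cite{ABO1} proved that the multiplicative random walk on $\pos_d$ with Beta type II increments satisfies analogues of the Matsumoto-Yor theorem and of the Dufresne identity.
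For $d=1$, these are basic instances of the solvability of directed polymers, and~\cite{ABO1} raises the question of matrix-valued polymer models.
Such a model was introduced by the same authors in~\cite{ABO2}, after a continuous-time version in~\cite{OC}.
We describe it in rotated coordinates.

Call $(x,n)\in\mathbb{Z}^2$ a \emph{site} if $x+n$ is even.
Fix $\theta>0$ and attach to the sites independent $d\times d$ inverse Wishart matrices $V(x,n)$ with parameter $2\theta+\frac{d-1}{2}$; this covers all admissible parameters.
Given positive semidefinite matrices $Z(x,0)$, the \emph{inverse Wishart polymer} of dimension $d$ is defined by
\begin{equation}
\label{eq:polymer}
Z(x,n):=S^{1/2}\,V(x,n)\,S^{1/2},\qquad S:=Z(x-1,n-1)+Z(x+1,n-1).
\end{equation}

For $d=1$ this is the log-gamma polymer of Sepp\"al\"ainen~\cite{Sep}.
Its free energy has Tracy-Widom fluctuations~\cite{BCR}.
Its full scaling limit, obtained by Zhang~\cite{Zha}, is the \emph{directed landscape} $\cL$ of Dauvergne, Ortmann and Vir\'ag~\cite{DOV}, the random environment that drives the KPZ fixed point~\cite{MQR}.

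For $d\geq2$, the map $S\mapsto S^{1/2}VS^{1/2}$ is neither additive nor monotone, so that solutions can no longer be superposed or compared.
For a point source, the law of $Z(x,n)$ is a marginal of a matrix Whittaker measure~\cite{ABO2}.
Krajenbrink and Le Doussal~\cite{KLD} found invariant measures and a classical integrable structure at weak noise.
Barraquand and Ouyang~\cite{BO} constructed stationary versions of the model rigorously and formulated conjectures on the growth of $\log\det Z$.
The question we address is what replaces the KPZ fixed point when the partition function is a matrix.

\subsection{Contributions of this work}

The answer involves the \emph{extended} directed landscape of Dauvergne and Zhang~\cite{DZ1}.
Write $\R^k_{\leq}:=\{\bx\in\R^k: x_1\leq\dots\leq x_k\}$ and $y^k:=(y,\dots,y)$.
For $\bx,\by\in\R^k_\leq$, the quantity $\cL(\bx,s;\by,t)$ is the largest total length of $k$ disjoint paths from the points $(x_i,s)$ to the points $(y_i,t)$; see Section~\ref{subsec:landscape}.
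Let $\psi$ be the digamma function and set
\[
\sigma:=\Big(-\frac{\psi''(\theta)}{2}\Big)^{1/3},\qquad \rho:=\frac{2\sigma^2}{\psi'(\theta)} .
\]
Given a large integer $N$, we associate to a space variable $x$ and a time variable $t$ the even integers $\bar x:=2\lfloor \rho N^{2/3}x/2\rfloor$ and $\bar t:=2\lfloor Nt/2\rfloor$.
Let $\lambda_1(x,n)\geq\dots\geq\lambda_d(x,n)$ be the eigenvalues of $Z(x,n)$.

\begin{theorem}
\label{thm:intro}
Let $h$ be either a continuous real function with $h(x)\leq C(1+|x|)$, or the function equal to $0$ at the origin and to $-\infty$ elsewhere.
Let $Z(x,0)=\exp\{\sigma N^{1/3}h(\rho^{-1}N^{-2/3}x)\}\,I$.
Then, as $N\to\infty$,
\[
\sum_{i=1}^k\frac{\log\lambda_i(\bar y,\bar t)+\bar t\,\psi(\theta)}{\sigma N^{1/3}}
\;\longrightarrow\;
\sup_{\bx\in\R^k_\leq}\Big\{\sum_{i=1}^k h(x_i)+\cL(\bx,0;y^k,t)\Big\}
\]
in the sense of finite-dimensional distributions in $1\leq k\leq d$, $y\in\R$ and $t>0$.
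\end{theorem}

Thus, although each site carries $d(d+1)/2$ random variables, one scalar landscape drives the whole spectrum in the limit.

The eigenvalues do not evolve autonomously, since the spectrum of a sum depends on the relative position of the summands.
The right variables are the \emph{mixed discriminants}, that is, the coefficients of the polynomial $\det(I+\sum_x\zeta_xZ(x,n))$.
Our main result concerns these, and allows initial matrices that do not commute (see Theorem~\ref{thm:main} for the precise hypotheses).

\begin{theorem}
\label{thm:intro2}
If the rescaled logarithms of the mixed discriminants converge at time $0$ to a function $h_0$, with a uniform linear upper bound, then they converge jointly at all later times to
\[
h_t(\by)=\sup_{\bx}\{h_0(\bx)+\cL(\bx,0;\by,t)\}.
\]
\end{theorem}

The proof uses no formula for the law of $Z$ and has three steps.
First, we linearise~\eqref{eq:polymer}: the polymer is the Gram matrix of $d$ waves that propagate through a random linear network whose dimension doubles at each step.
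This rests on the consistency of inverse Wishart laws under taking corners (see e.g.~\cite{Ass}).
For a network of $2\times2$ unitary matrices, a relation of this kind between wave amplitudes and intensities goes back to Saul, Kardar and Read~\cite{SKR}.

Second, we show that interference between waves changes free energies only by logarithmic terms, uniformly in the dimension.
Together with the characterisation of $\cL$ in~\cite{DZ2}, this proves that $h_t$ is a \emph{lower} bound for the limit.

Third, we exhibit a stationary solution of~\eqref{eq:polymer} whose profile is a Doob transform of the Beta type II walk of~\cite{ABO1}.
The scaling limit of this profile is also stationary for the extended landscape.
The two evolutions are then ordered, share a stationary law and have the same speed, and this forces them to agree.

Apart from classical facts, we rely on results about the scalar polymer~\cite{Sep,Zha} and about the landscape~\cite{DOV,DZ1,DZ2}.
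They are stated in Sections~\ref{sec:scalar} and~\ref{subsec:landscape}.

\subsection{Related aspects}

We prove convergence of finite-dimensional distributions, around the vertical direction of the lattice; we do not address tightness in the uniform topology.
For $h\equiv0$, the work of Ferrari~\cite{Fer} suggests that the limiting eigenvalues at one point are, up to scale, the top $d$ points of the GOE edge process, but we do not prove this.
It is natural to expect Theorem~\ref{thm:intro2} to hold for other nondegenerate orthogonally invariant weights, and for the matrix stochastic heat equation of~\cite{KLD}.

\subsection{Organisation of the article}

Section~\ref{sec:scalar} recalls the scalar theory, and Section~\ref{sec:prelim} collects facts on matrices and on the landscape.
In Section~\ref{sec:main} we state the main theorem, linearise the model and prove the lower bound.
Section~\ref{sec:stationary} treats the stationary solution and completes the proof.
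Appendix~\ref{app:frames} contains an anti-concentration estimate, and Appendix~\ref{app:triangular} the asymptotics of products of triangular matrices.

\section{Motivation: the scalar case}
\label{sec:scalar}

Let $d=1$.
Let $z(x,m;y,n)$ be the sum, over paths with steps $(\pm1,1)$ from $(x,m)$ to $(y,n)$, of the product of the weights $V$ along the path, the first site excluded.
Then
\begin{equation}
\label{eq:superposition}
Z(y,n)=\sum_x Z(x,m)\,z(x,m;y,n).
\end{equation}
We will use the following known results.

\begin{enumerate}[(S1)]
\item \cite{Zha} The function $(x,s;y,t)\mapsto\big(\log z(\bar x,\bar s;\bar y,\bar t)+(\bar t-\bar s)\psi(\theta)\big)/(\sigma N^{1/3})$ converges in law to $\cL$, uniformly on compact subsets of $\{s<t\}$.

\item \cite[Theorem 2.4]{Sep} Let $f(v):=\min_{|u|<\theta}\{-\frac{1+v}{2}\psi(\theta-u)-\frac{1-v}{2}\psi(\theta+u)\}$.
This function is smooth and even on $(-1,1)$, with $f''<0$ and $f(0)=-\psi(\theta)$.
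There is $C$ such that, for all large $n$, all sites $(x,n)$ with $|x|\leq n/2$ and all $b>0$,
\[
\Prob\big(|\log z(0,0;x,n)-nf(x/n)|\geq bn^{1/3}\big)\leq C/b .
\]
Much stronger bounds, also uniform in the direction, are in~\cite{BSS}.

\item \cite[Theorems 2.1 and 3.3]{Sep} Let $|u|\leq\theta/2$ and $Z(0,0)=1$.
Let the ratios $Z(x+2,0)/Z(x,0)$ be i.i.d., each a quotient of independent gamma variables with parameters $\theta+u$ and $\theta-u$.
Then the ratios have the same joint law at all times, and
\begin{align*}
\E\log Z(x,n)&=-\tfrac{n+x}{2}\,\psi(\theta-u)-\tfrac{n-x}{2}\,\psi(\theta+u),\\
\operatorname{Var}\log Z(x,n)&\leq C\big(n^{2/3}+|x|+|u|n\big).
\end{align*}
Here, the bound $Cn^{2/3}$ of~\cite{Sep} holds at the characteristic point $x=O(|u|n)$, and the other terms account for the i.i.d.\ increments between that point and $x$.
\end{enumerate}

The sum~\eqref{eq:superposition} has at most $n-m+1$ terms, so its logarithm is within $\log(n-m+1)$ of the logarithm of the largest term.
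This is how (S1) leads to a variational formula.
For $d\geq2$ there is no identity like~\eqref{eq:superposition}, but we will see in Proposition~\ref{prop:maxplus} that this approximate version of it survives.

\section{Preliminaries}
\label{sec:prelim}

Constants $c,C>0$ may depend on $d$ and $\theta$.
We write $\oP$ for a quantity that tends to $0$ in probability as $N\to\infty$, and $e_1,e_2,\dots$ for the standard basis vectors.

\subsection{Inverse Wishart matrices}

We denote by $|a|$ the determinant of a matrix $a$.
The measure $\mu(\diff a):=|a|^{-(k+1)/2}\prod_{i\leq j}\diff a_{ij}$ on $\pos_k$ is invariant under inversion and under $a\mapsto g^\top ag$ for invertible $g$.
For $\beta>\frac{k-1}{2}$, the inverse Wishart law $\IW_k(\beta)$ has $\mu$-density proportional to $|a|^{-\beta}e^{-\tr[a^{-1}]}$, and is invariant under orthogonal conjugation.

Throughout, \emph{triangular} means upper triangular with positive diagonal.
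Each $a\in\pos_k$ has a unique Cholesky decomposition $a=u^\top u$ and a unique decomposition $a=pp^\top$, with $u$ and $p$ triangular, and
\begin{equation}
\label{eq:jacobian}
\mu(\diff a)=2^k\prod_j u_{jj}^{-j}\diff u=2^k\prod_j p_{jj}^{-(k+1-j)}\diff p .
\end{equation}
It follows that $(pp^\top)^{-1}\sim\IW_k(2\theta+\frac{k-1}{2})$ when the entries of $p$ are independent, $p_{jj}^2$ is gamma with parameter $2\theta+\frac{j-1}{2}$, and $p_{ij}\sim\mathcal N(0,1/2)$ for $i<j$ (see~\cite[Appendix B]{ABO1}).
These laws do not depend on $k$.
Hence, for $k\leq q$,
\begin{equation}
\label{eq:corner}
\text{the top left $k\times k$ corner of an $\IW_q(2\theta+\tfrac{q-1}{2})$ matrix has law $\IW_k(2\theta+\tfrac{k-1}{2})$.}
\end{equation}
By orthogonal invariance, the law of the polymer is unchanged if $S^{1/2}VS^{1/2}$ in~\eqref{eq:polymer} is replaced with $u^\top Vu$, where $S=u^\top u$ (see~\cite[Appendix A]{ABO1}).

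\subsection{Mixed discriminants}

Let $\bx=(x_1\leq\dots\leq x_k)$, with $k\leq d$, be such that all $(x_i,n)$ are sites, and let $m_x$ be the multiplicity of $x$ in $\bx$.
Define
\[
D(\bx,n):=\text{coefficient of }\zeta_{x_1}\cdots\zeta_{x_k}\text{ in }\Big|I+\sum_x\zeta_xZ(x,n)\Big| .
\]
The following properties are elementary, the first being the Cauchy-Binet formula.
\begin{enumerate}[(D1)]
\item If $Z(x,n)=w_x^\top w_x$ and the matrices $w_x$ are stacked vertically, then $D(\bx,n)$ is the sum of the squares of the $k\times k$ minors that use exactly $m_x$ rows of each $w_x$.
\item $D(\bx,n)\prod_xm_x!$ is a fixed multilinear function of $Z(x_1,n),\dots,Z(x_k,n)$.
This function is nonnegative on positive semidefinite matrices, hence nondecreasing in each argument.
\item $D(x^k,n)$ is the $k$-th elementary symmetric function of the eigenvalues of $Z(x,n)$, so it lies between $\lambda_1\cdots\lambda_k$ and $\binom dk\lambda_1\cdots\lambda_k$.
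\item If $k=d$, replacing every $Z(x,n)$ with $g^\top Z(x,n)g$ multiplies $D(\bx,n)$ by $|g|^2$.
\end{enumerate}

\subsection{The directed landscape}
\label{subsec:landscape}

A \emph{pattern} with top row $\bx\in\R^k_\leq$ is a real array $z^j_i$, with $1\leq j\leq k$ and $1\leq i\leq k-j+1$, such that $z^1_i=x_i$ and $z^j_i\leq z^{j+1}_i\leq z^j_{i+1}$.
For continuous functions $F=(F_1,\dots,F_k)$ on $\R$, set
\begin{equation}
\label{eq:Phi}
\Phi[F](\bx):=\max\sum_{j=1}^k\Big(\sum_{i=1}^{k-j+1}F_j(z^j_i)-\sum_{i=1}^{k-j}F_j(z^{j+1}_i)\Big),
\end{equation}
where the maximum is over patterns with top row $\bx$.
This is $\sum_jF_j(x_1)$ plus the last passage value of $k$ disjoint paths that start at abscissa $x_1$ on the lines $F_1,\dots,F_k$ and end on the line $F_1$ at $x_1,\dots,x_k$.
By the Schur-Horn theorem, the vector $(\sum_iz^j_i-\sum_iz^{j+1}_i)_{j\leq k}$ ranges over the convex hull of the permutations of the top row.
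Therefore, for $\bx,\bz\in\R^k_\leq$,
\begin{equation}
\label{eq:quadratic}
F_j(z)=-(z-x_j)^2\ \text{ for all } j\qquad\Longrightarrow\qquad\Phi[F](\bz)=-\sum_{i}(z_i-x_i)^2 .
\end{equation}

We will use the following known results.
\begin{enumerate}[(L1)]
\item \cite{DOV} The directed landscape is a random continuous function $\cL(x,s;y,t)$, $s<t$.
It has independent increments over disjoint time intervals.
Its law is invariant under time shifts and under $\cL\mapsto a^{-1}\cL(a^2x,a^3s;a^2y,a^3t)$, $a>0$.
For $s,t$ in a bounded interval, $|\cL(x,s;y,t)+(x-y)^2/(t-s)|$ is at most a finite random multiple of $1+|x|+|y|$.

\item \cite{DZ1} The length of a continuous path $\pi\colon[s,t]\to\R$ is the infimum of the sums $\sum_j\cL(\pi(r_{j-1}),r_{j-1};\pi(r_j),r_j)$ over partitions of $[s,t]$.
Let $\cL(\bx,s;\by,t)$ be the supremum of the total length of paths $\pi_i$ from $x_i$ to $y_i$ with $\pi_1<\dots<\pi_k$ on $(s,t)$.
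Almost surely, this function is finite and continuous, extends $\cL$, and satisfies
\[
\cL(\bx,s;\by,t)=\max_{\bz}\{\cL(\bx,s;\bz,r)+\cL(\bz,r;\by,t)\},\qquad s<r<t.
\]
By definition, $\cL(\bx,s;\by,t)\leq\sum_i\cL(x_i,s;y_i,t)$.

\item \cite{DZ1} There is a parabolic Airy line ensemble $\cA_1>\cA_2>\cdots$ such that
\[
\cL(0^k,0;\by,1)=\Phi[\cA_1,\dots,\cA_k](\by)\qquad\text{for all $k$ and $\by\in\R^k_\leq$.}
\]
The variables $\cA_j(0)$ are integrable.
By the Brownian Gibbs property~\cite{CH}, the law of $(\cA_j-\cA_j(0))_{j\leq k}$ on $[-1,1]$ is absolutely continuous with respect to that of $k$ independent two-sided Brownian motions of variance $2$.

\item \cite{DZ2} Let $\mathcal M(x,s;y,t)$ be a random real function of rational arguments, $s<t$, with independent increments over disjoint time intervals.
Suppose that $\mathcal M(x,s;y,t)\geq\mathcal M(x,s;z,r)+\mathcal M(z,r;y,t)$ a.s.\ for $s<r<t$.
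Suppose also that, for all $s<t$ and every real function $\varphi$ on a finite subset of $\Q$, the process $y\mapsto\max_x\{\varphi(x)+\mathcal M(x,s;y,t)\}$ has the same law as it has with $\cL$ in place of $\mathcal M$.
Then $\mathcal M$ has the law of the restriction of $\cL$ to rational arguments.
\end{enumerate}

\section{Main results}
\label{sec:main}

\subsection{The scaling limit}

For each $N$, consider the polymer of dimension $d$ started from deterministic positive semidefinite matrices $Z(x,0)$, which may depend on $N$.
For $t\geq0$, $k\leq d$ and $\by\in\R^k_\leq$, set
\begin{equation}
\label{eq:hN}
h^N_t(\by):=\frac{\log D(\bar\by,\bar t)+k\,\bar t\,\psi(\theta)}{\sigma N^{1/3}} .
\end{equation}
We assume that, for every $k\leq d$, there is $h_0\colon\R^k_\leq\to[-\infty,\infty)$, not identically $-\infty$, such that:
\begin{enumerate}[(H1)]
\item $h^N_0(\bx)\leq C_0(1+\sum_i|x_i|)$ for all $\bx$ and $N$, for some constant $C_0$;
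\item for every $\bx$, we have $\limsup_N h^N_0(\bx_N)\leq h_0(\bx)$ for all sequences $\bx_N\to\bx$, and $h^N_0(\bx_N)\to h_0(\bx)$ for at least one of them.
\end{enumerate}
Condition (H2) is convergence of hypographs, the usual notion for the KPZ fixed point.

\begin{theorem}
\label{thm:main}
Under {\rm(H1)} and {\rm(H2)}, as $N\to\infty$,
\[
h^N_t(\by)\longrightarrow h_t(\by):=\sup_{\bx\in\R^k_\leq}\{h_0(\bx)+\cL(\bx,0;\by,t)\}
\]
in the sense of finite-dimensional distributions in $k\leq d$, $\by\in\R^k_\leq$ and $t>0$.
\end{theorem}

By (L1) and (L2), the limit is a Markov process in $t$.
Theorem~\ref{thm:intro} follows from (D2) and (D3), since its initial data satisfy the hypotheses with $h_0(\bx)=\sum_ih(x_i)$.

\begin{rem}
The point source of~\cite{ABO2} has $Z(0,0)=V(0,0)$ and $Z(x,0)=0$ otherwise; it is covered by conditioning on $V(0,0)$.
The limit of the $k$-th eigenvalue is then the space-time field $\cL(0^k,0;y^k,t)-\cL(0^{k-1},0;y^{k-1},t)$, which equals $\cA_k(y)$ at $t=1$.
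In particular, $n^{-1}\log|Z(0,n)|\to-d\,\psi(\theta)$ in probability along even $n$.
\end{rem}

The theorem also describes relative positions.
Indeed, the $j$-th elementary symmetric function of the eigenvalues of $Z(y,n)^{-1}Z(y',n)$ is $D(\by,n)/D(y^d,n)$, where $\by$ consists of $d-j$ copies of $y$ and $j$ copies of $y'$.
Combining this with (L3) gives, for example:

\begin{corollary}
Let $d=2$, start from a point source, and take $t=1$ and $y<y'$.
The logarithm of the ratio of the larger to the smaller eigenvalue of $Z(\bar y,\bar t)^{-1}Z(\bar y',\bar t)$, divided by $\sigma N^{1/3}$, converges in law to
\[
\gamma(y)+\gamma(y')-2\min_{[y,y']}\gamma,\qquad\text{where }\gamma:=\cA_1-\cA_2,
\]
jointly for finitely many pairs $(y,y')$.
\end{corollary}

In other words, the matrices, seen up to scalars as points of the hyperbolic plane, lie asymptotically on the real tree coded by $\gamma$.
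Trees arise in a similar way from long hyperbolic Brownian bridges~\cite{CM}.

\subsection{Linearisation}

Fix $N$.
For $n\geq-N^2$, let $q_n:=2^{n+N^2}(d+1)$ and attach to each site $(x,n)$ a copy $E(x,n)$ of $\R^{q_n}$.
(The starting time $-N^2$ only ensures that every rescaled time is eventually covered.)
For $n>-N^2$, let $G(x,n)$ be independent $q_n\times q_n$ matrices of the form $Y^{1/2}O$, where $Y\sim\IW_{q_n}(2\theta+\frac{q_n-1}{2})$ and $O$ is an independent Haar orthogonal matrix.
We call this family the \emph{network}, and we consider the linear recursion
\begin{equation}
\label{eq:linear}
w(x,n):=G(x,n)\begin{pmatrix}w(x-1,n-1)\\ w(x+1,n-1)\end{pmatrix}.
\end{equation}

\begin{proposition}
\label{prop:linear}
Let $k\leq d$, and let $w(x,m)$ be $q_m\times k$ matrices independent of the network after time $m$.
Then $Z(x,n):=w(x,n)^\top w(x,n)$, $n\geq m$, has the law of the polymer of dimension $k$ started from $Z(\cdot,m)$.
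\end{proposition}

\begin{proof}
Condition on everything up to time $n-1$.
The stacked matrix in~\eqref{eq:linear} has Gram matrix $S=Z(x-1,n-1)+Z(x+1,n-1)$, so it equals $HS^{1/2}$ for some $H$ with orthonormal columns.
Thus $Z(x,n)=S^{1/2}(H^\top G^\top GH)S^{1/2}$, where $G=G(x,n)$.
By orthogonal invariance and~\eqref{eq:corner}, the middle factors have law $\IW_k(2\theta+\frac{k-1}{2})$, and they are independent for different $x$.
\end{proof}

We say that such a polymer is \emph{realised in the network}.
All polymers of dimension at most $d$, with arbitrary initial data, can be realised in the same network.

For $\bx=(x_1\leq\dots\leq x_k)$, let $E(\bx,n)$ be the span of the products $v_1\wedge\dots\wedge v_k$ with $v_i\in E(x_i,n)$.
These spaces form an orthogonal decomposition of $\bigwedge^k\bigoplus_xE(x,n)$, and $E(\bx,n)\cong\bigotimes_x\bigwedge^{m_x}E(x,n)$.
The recursion~\eqref{eq:linear} defines a linear map from time $m$ to time $n>m$.
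Let $T(\bx,m;\by,n)\colon E(\bx,m)\to E(\by,n)$ be the blocks of its $k$-th exterior power.
For given $\by$, at most $(n-m+1)^k$ blocks are nonzero.
Using the Hilbert-Schmidt norm, define
\[
\Lambda(\bx,m;\by,n):=\frac{\|T(\bx,m;\by,n)\|^2}{\dim E(\bx,m)} .
\]
The next result is our substitute for~\eqref{eq:superposition}.

\begin{proposition}
\label{prop:maxplus}
For any polymer of dimension at least $k$ realised in the network from time $m$, any $n>m$ and any $k$-tuple $\by$,
\[
\E\,\Big|\log D(\by,n)-\max_{\bx}\log\big(D(\bx,m)\,\Lambda(\bx,m;\by,n)\big)\Big|\leq C\log(n-m+1).
\]
The constant $C$ depends only on $d$.
Almost surely, if one of the two terms is $-\infty$ then so is the other, and the difference is read as $0$.
\end{proposition}

\begin{proof}
By (D1), $D$ is the sum of the corresponding quantities for the $k\times k$ principal submatrices, which are again polymers realised in the network.
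So we may assume that the dimension is $k$.
Let $\omega(\bx,n)$ be the component in $E(\bx,n)$ of the wedge product of the $k$ columns of $w(\cdot,n)$.
By (D1), $D(\bx,n)=\|\omega(\bx,n)\|^2$.

Let $O=(O_x)$ be independent Haar orthogonal transformations of the spaces $E(x,m)$, and replace each $G(x,m+1)$ with $G(x,m+1)(O_{x-1}\oplus O_{x+1})$.
This changes neither the law of the network nor the values $\Lambda(\bx,m;\by,n)$, and it turns $D(\by,n)$ into
\[
X:=\Big\|\sum_{\bx}T(\bx,m;\by,n)\,O\,\omega(\bx,m)\Big\|^2 .
\]
Condition on everything except $O$.
Let $M:=\max_{\bx}D(\bx,m)\Lambda(\bx,m;\by,n)$, attained at $\bx^*$.

The exterior powers of $\R^q$ are absolutely irreducible and pairwise inequivalent representations of the orthogonal group.
Hence the same holds for the spaces $E(\bx,m)$ under the product group, and Schur orthogonality gives
\[
\E X=\sum_{\bx}D(\bx,m)\Lambda(\bx,m;\by,n)\leq(n-m+1)^kM .
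\]
This settles the case $M=0$, and otherwise gives $\E\log^+(X/M)\leq C\log(n-m+1)$.

Now condition also on the $O_x$ with $x\notin\bx^*$.
A $k$-tuple having the same multiplicities as $\bx^*$ at the points of $\bx^*$ equals $\bx^*$.
So Schur orthogonality for the remaining $O_x$ shows that the conditional mean of $X$ is at least $M$.
Moreover, $X$ depends on $O_x$ only through the image of an orthonormal $k$-frame whose span contains the columns of $w(x,m)$, and it is a polynomial of degree at most $2k$ in these frames.
Lemma~\ref{lem:frames} gives $\E\log(X/M)\geq-C$.
The two bounds together prove the claim.
\end{proof}

For a $k$-tuple $\bx$, the \emph{polymer started from $(\bx,m)$} is the polymer of dimension $k$ for which the $i$-th column of $w(\cdot,m)$ is $e_i\in E(x_i,m)$.
Denote its mixed discriminants by $D_{\bx,m}$.
Its $i$-th diagonal entry is the scalar polymer started from the unit vector $e_i\in E(x_i,m)$.
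Thus $z_{ij}:=Z(y_j,n)_{ii}$ has the law of $z(x_i,m;y_j,n)$.

\begin{corollary}
\label{cor:basic}
Statements {\rm(i)} and {\rm(ii)} below hold up to errors of $L^1$ norm at most $C\log(n-m+1)$, and {\rm(iii)} and {\rm(iv)} hold exactly.
The sums are over permutations $\pi$.
\begin{enumerate}[\rm(i)]
\item $\log\Lambda(\bx,m;\by,n)=\log D_{\bx,m}(\by,n)$ and $\log\Lambda(x_i,m;y_j,n)=\log z_{ij}$.
\item $\log\Lambda(\bx,m;\by,n)\geq\log\Lambda(\bx,m;\bz,l)+\log\Lambda(\bz,l;\by,n)$ for any given $\bz$ and $m<l<n$.
\item If the $y_j$ are distinct, then $D_{\bx,m}(\by,n)^{1/2}\geq\prod_iz_{ii}^{1/2}-\sum_{\pi\neq\mathrm{id}}\prod_iz_{i\pi(i)}^{1/2}$.
\item $\Lambda(\bx,m;\by,n)\leq C\sum_\pi\prod_i\Lambda(x_i,m;y_{\pi(i)},n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $D_{\bx,m}(\cdot,m)$ is the indicator of $\bx$, item (i) is a case of Proposition~\ref{prop:maxplus}.
For (ii), apply the proposition to the same polymer between times $l$ and $n$, keep the term $\bz$ of the maximum, and use (i) twice.

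Next, $T(\bx,m;\by,n)(v_1\wedge\dots\wedge v_k)$ is the sum of the products $\bigwedge_iT(x_i,m;y_{\pi(i)},n)v_i$ over the distinct rearrangements of $\by$.
The norm of each product is at most the product of the norms, with equality if the $y_j$ are distinct.
Taking $v_i=e_i$ gives (iii).
Squaring and summing over all choices of basis vectors $v_i$ gives (iv), because $\dim E(\bx,m)\geq(q_m/k)^k$.
\end{proof}

\subsection{The landscape of the network}

For $\bx,\by\in\R^k_\leq$ and $s<t$, set
\[
\cL_N(\bx,s;\by,t):=\frac{\log\Lambda(\bar\bx,\bar s;\bar\by,\bar t)+k(\bar t-\bar s)\psi(\theta)}{\sigma N^{1/3}} .
\]
By Proposition~\ref{prop:maxplus}, any polymer realised in the network satisfies
\begin{equation}
\label{eq:variational}
h^N_t(\by)=\max_{\bx}\{h^N_s(\bx)+\cL_N(\bx,s;\by,t)\}+\oP .
\end{equation}

\begin{proposition}
\label{prop:k=1}
For $k=1$, the restriction of $\cL_N$ to rational arguments converges in law to that of $\cL$.
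\end{proposition}

\begin{proof}
Let $\varphi$ be a real function on a finite subset of $\Q$.
Realise in the network the scalar polymer with $Z(\bar x,\bar s)=\exp\{\sigma N^{1/3}\varphi(x)\}$ for $x$ in this set, and $Z(\cdot,\bar s)=0$ elsewhere.
By~\eqref{eq:superposition} and (S1), its rescaled logarithm at time $\bar t$ converges in finite-dimensional distributions to $\max_x\{\varphi(x)+\cL(x,s;\cdot,t)\}$.
By Proposition~\ref{prop:maxplus}, so does $\max_x\{\varphi(x)+\cL_N(x,s;\cdot,t)\}$.

In particular, each value of $\cL_N$ is tight.
Any subsequential limit has independent increments by construction, and satisfies the inequality in (L4) by Corollary~\ref{cor:basic}(ii).
The claim follows from (L4).
\end{proof}

By Skorokhod's theorem, \emph{we assume from now on that all the networks and $\cL$ are defined on one probability space, and that the convergence in Proposition~\ref{prop:k=1} is almost sure}.
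We will prove Theorem~\ref{thm:main} as a convergence in probability under this coupling.
The next lemma controls distant starting points.

\begin{lemma}
\label{lem:far}
For $\lambda>0$ and $y\in\R$, there is $C_{\lambda,y}$ such that, whenever $t_N\to t>0$ and $b>0$,
\[
\limsup_{N}\Prob\Big(\sup_x\{\lambda|x|+\cL_N(x,0;y,t_N)\}>\lambda^2t+b\Big)\leq C_{\lambda,y}\,\frac{(1+t)^{1/2}}{b} .
\]
\end{lemma}

\begin{proof}
Realise in the network the two scalar polymers of (S3) with $u=\pm\lambda/(\sigma N^{1/3})$, and let $h^{\pm}$ be their rescaled logarithms~\eqref{eq:hN}.
The initial profiles $h_0^\pm$ are random walks whose drift and variance per unit length tend to $\pm2\lambda$ and $2$.
The maximum of a random walk with negative drift has mean at most the variance over twice the absolute drift.
Hence $\xi_N:=\sup_x\{\lambda|x|-\max_\pm h^\pm_0(x)\}\geq0$ has bounded mean.
By~\eqref{eq:variational}, the supremum in the statement is at most $\xi_N+\max_\pm h^\pm_{t_N}(y)+\oP$.
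By (S3), the mean of $h^\pm_{t_N}(y)$ tends to $\lambda^2t\pm2\lambda y$, and its variance is at most $C(t^{2/3}+|y|+\lambda t)+o(1)$.
We conclude by Markov's inequality.
\end{proof}

\subsection{The lower bound}

Paths may start or end at the same point.
We first show that separating them has a cost of the order of the typical fluctuations.

\begin{lemma}
\label{lem:separate}
For all $K\geq1$ and $\eta>0$, there are $b$ and $\ell_0$, independent of $N$, such that, for even $m$, even $\ell\geq\ell_0$ and $\max_i|x_i-y_i|\leq K\ell^{2/3}$,
\[
\Prob\big(\log\Lambda(\bx,m;\by,m+\ell)\geq k\ell f(0)-b\,\ell^{1/3}\big)\geq1-\eta .
\]
\end{lemma}

\begin{proof}
Take $m=0$ to lighten the notation.
Let $n_1<\dots<n_p$ be the numbers $2^{-i}\ell$ and $\ell-2^{-i}\ell$, for $1\leq i\leq\frac34\log_2\ell$, rounded to even integers.
Put $r_j:=\min(n_j,\ell-n_j)$ and $\tau_j:=n_{j+1}-n_j$.
Then $r_j$, $r_{j+1}$ and $\tau_j$ are comparable, and $r_1,r_p$ are of order $\ell^{1/4}$.
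For a constant $a\geq K$, set
\[
\delta_j:=a\,\ell^{1/15}r_j^{3/5},\qquad \mathsf e_j:=\delta_j^2/r_j=a^2\ell^{2/15}r_j^{1/5},
\]
so that $\delta_j/r_j\leq Ca\ell^{-1/30}$ and
\begin{equation}
\label{eq:sums}
\sum_j\mathsf e_j\leq Ca^2\ell^{1/3},\qquad\sum_jr_j^{1/3}/\mathsf e_j\leq Ca^{-2}.
\end{equation}
Let $x^j_i$ be an even integer nearest to $x_i+(y_i-x_i)n_j/\ell+i\delta_j$.
Then $x^j_{i+1}-x^j_i\geq\delta_j/2$ and $|x^{j+1}_i-x^j_i|\leq C\delta_j$ for large $\ell$.

Fix $j<p$, and consider the variables $z_{ii'}$ associated with $(\bx^j,n_j)$ and $(\bx^{j+1},n_{j+1})$.
Let $v_{ii'}:=(x^{j+1}_{i'}-x^j_i)/\tau_j$, and fix a small $\kappa>0$.
Outside an event of probability $C_\kappa r_j^{1/3}/\mathsf e_j$, we have
\begin{align*}
|\log z_{ii'}-\tau_jf(v_{ii'})|&\leq\kappa\,\mathsf e_j&&\text{if }|v_{ii'}|\leq1/2,\\
\log z_{ii'}&\leq\tau_j(f(0)-c)&&\text{if }|v_{ii'}|>1/2 .
\end{align*}
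The first line is (S2).
For the second, $z_{ii'}=0$ if $|v_{ii'}|>1$; otherwise, apply (S2) to both terms on the right of $z(0,0;x,\tau)\leq z(0,0;x,2\tau)/z(x,\tau;x,2\tau)$, and use $f(1/4)<f(0)$ and $\mathsf e_j=o(\tau_j)$.

On this good event, $\sum_i\log z_{ii}\geq k\tau_jf(0)-C\mathsf e_j$.
A permutation that uses a slope exceeding $1/2$ in absolute value has a sum smaller than this by $c\tau_j$.
For any other permutation $\pi\neq\mathrm{id}$, undoing an inversion keeps the slopes in $[-1/2,1/2]$ and, since $f''<0$, increases $\tau_j\sum_if(v_{i\pi(i)})$ by at least $c\delta_j\delta_{j+1}/\tau_j\geq c\,\mathsf e_j$.
If $\kappa$ is small enough, the identity therefore beats every other permutation by $c\,\mathsf e_j$.
By Corollary~\ref{cor:basic}(iii),
\[
\log D_{\bx^j,n_j}(\bx^{j+1},n_{j+1})\geq k\tau_jf(0)-C\mathsf e_j .
\]

For the time interval $[0,n_1]$, a crude bound suffices.
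By~\eqref{eq:polymer}, we have $Z(x,n)\geq\lambda_{\min}(V(x,n))\,Z(x\pm1,n-1)$ in the semidefinite order.
Follow a lattice path from $(x_i,0)$ to $(x^1_i,n_1)$, which exists for large $\ell$.
The polymer started from $(\bx,0)$ then satisfies $Z(x^1_i,n_1)\geq c_i\,e_ie_i^\top$, with $\E|\log c_i|\leq Cn_1$.
By (D2), $D_{\bx,0}(\bx^1,n_1)\geq\prod_ic_i/k!$.
The interval $[n_p,\ell]$ is treated in the same way, so these two intervals cost $O(\ell^{1/4})$ in $L^1$.

Finally, concatenate all the intervals by Corollary~\ref{cor:basic}(i)--(ii), with a total $L^1$ error $O(\log^2\ell)$.
By~\eqref{eq:sums}, the claim follows on choosing $a$ large and $b=Ca^2$.
\end{proof}

\begin{proposition}
\label{prop:lower}
For deterministic $\bx_N\to\bx$ and $\by$ in $\R^k_\leq$, and $s<t$,
\[
\cL_N(\bx_N,s;\by,t)\geq\cL(\bx,s;\by,t)-\oP .
\]
\end{proposition}

\begin{proof}
Suppose first that $\bx_N=\bx$, that all the arguments are rational, and that $\bx$ and $\by$ each have distinct entries.
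Call a \emph{chain} a sequence of rational times $s=r_0<\dots<r_p=t$ together with rational tuples $\bx=\bx^0,\dots,\bx^p=\by$, each with distinct entries.
Call the chain \emph{good} if, for each $j$, the identity is the unique permutation maximising $\sum_i\cL(x^{j-1}_i,r_{j-1};x^j_{\pi(i)},r_j)$.
Its \emph{value} is the sum over $j$ of these maxima.
By Corollary~\ref{cor:basic}(i)--(iii) and our coupling, on the event that a given chain is good, $\cL_N(\bx,s;\by,t)$ is at least its value minus $\oP$.

As there are countably many chains, it suffices to show that the supremum of the values of good chains is at least $\cL(\bx,s;\by,t)$.
Take paths $\pi_1<\dots<\pi_k$ from $\bx$ to $\by$; their mutual distances are at least some $\delta>0$.
Sample them along a rational partition of mesh $\epsilon$.
In each time step, every permutation other than the identity increases the sum of the squared displacements by at least $2\delta^2$.
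By the bound in (L1), the identity is then the unique maximiser once $\epsilon$ is small.
By the definition of length, the resulting value is at least the total length of the paths.
By continuity, the sampled points can be moved to rational ones with an arbitrarily small loss.

In general, choose rational $s'\in[s+\epsilon,s+2\epsilon]$ and $t'\in[t-2\epsilon,t-\epsilon]$.
Choose rational $\bx',\by'$ with distinct entries, within $\epsilon^{2/3}$ of $\bx,\by$.
By Lemma~\ref{lem:separate}, for large $N$, each of $\cL_N(\bx_N,s;\bx',s')$ and $\cL_N(\by',t';\by,t)$ is at least $-C_\eta\epsilon^{1/3}$ with probability at least $1-\eta$.
Apply Corollary~\ref{cor:basic}(ii) and the first case.
Then let $\epsilon\to0$, using the continuity in (L2), and finally $\eta\to0$.
\end{proof}

\section{Stationary solutions and the upper bound}
\label{sec:stationary}

Throughout this section, $k\leq d$ is fixed, and $B=(B_1,\dots,B_k)$ consists of independent two-sided Brownian motions of variance $2$, independent of $\cL$ and of the networks.

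\subsection{A stationary matrix polymer}

Let $\nu$ be the law of a $k\times k$ triangular matrix $Q$ with independent entries, such that $Q_{jj}^2$ is gamma with parameter $\theta$ for all $j$, and $Q_{ij}\sim\mathcal N(0,1/2)$ for $i<j$.
Write $Z(x,n)=U(x,n)^\top U(x,n)$ for Cholesky decompositions.
By the \emph{ratios at time $n$} we mean the matrices $U(x\pm1,n-1)U(x,n)^{-1}$.

Define $Z$ at times $-1$ and $0$ by requiring that $U(0,0)=I$ and that the ratios at time $0$ be i.i.d.\ with law $\nu$.
Thus
\begin{equation}
\label{eq:walk}
U(x+2,0)=A_x\,U(x,0),\qquad A_x:=P_x^{-1}Q_x,
\end{equation}
with all $P_x,Q_x$ independent and of law $\nu$.
The \emph{stationary polymer} is the polymer of dimension $k$ with this initial condition.

The computation below is a Doob transform of the one behind the invariant measures of~\cite{KLD,BO}.
The transform is chosen so that all $k$ diagonal entries of the walk~\eqref{eq:walk} have zero logarithmic drift.

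\begin{proposition}
\label{prop:burke}
For every $n\geq0$, the ratios at time $n$ are i.i.d.\ with law $\nu$.
Consequently, for even $m\geq0$, the field $\big(U(0,m)^{-\top}Z(x,m+n)\,U(0,m)^{-1}\big)_{x,\,n\geq0}$ has the same law as $(Z(x,n))_{x,\,n\geq0}$.
\end{proposition}

\begin{proof}
Use the Cholesky form of~\eqref{eq:polymer}, which commutes with $Z\mapsto u^\top Zu$ for triangular $u$.
The second claim then follows from the first, which we prove by induction.
Let $a$, $b$, $z$, $z'$ be the values of $Z$ at the sites $(x-1,n)$, $(x+1,n)$, $(x,n-1)$, $(x,n+1)$.
The two ratios involving $z'$ are a fixed function of $V(x,n+1)$ and of the two ratios that link $z$ to $a$ and $b$.
Different values of $x$ use disjoint sets of these variables.
It is therefore enough to treat one $x$, and we may take $a=I$.

Put $\alpha:=\theta+\frac{k-1}{4}$ and $\chi(u^\top u):=\prod_ju_{jj}^{\,j-(k+1)/2}$ for triangular $u$.
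Let $Q\sim\nu$ and $y=u^\top u$.
By~\eqref{eq:jacobian}, the matrices $(Qu)^\top(Qu)$ and $(Q^{-1}u)^\top(Q^{-1}u)$ have $\mu$-densities at $y'$ equal, up to constants independent of $y$, to
\begin{equation}
\label{eq:steps}
|y'y^{-1}|^\alpha e^{-\tr[y'y^{-1}]}\,\frac{\chi(y')}{\chi(y)}
\qquad\text{and}\qquad
|yy'^{-1}|^\alpha e^{-\tr[yy'^{-1}]}\,\frac{\chi(y')}{\chi(y)},
\end{equation}
respectively.
Hence $(z,b)$ has density proportional to $|z|^{2\alpha}e^{-\tr[z(I+b^{-1})]}|b|^{-\alpha}\chi(b)$.
Integrating out $z$, the density of $b$ is proportional to
\[
|b|^\alpha|I+b|^{-2\alpha}\chi(b),
\]
which is a Beta type II kernel tilted by $\chi$.
Since $V\sim\IW_k(2\alpha)$, the conditional density of $z'$ is a constant times $|I+b|^{2\alpha}|z'|^{-2\alpha}e^{-\tr[(I+b)z'^{-1}]}$.
The density of $(z',b)$ is thus proportional to
\[
|z'|^{-\alpha}e^{-\tr[z'^{-1}]}\chi(z')\cdot|bz'^{-1}|^\alpha e^{-\tr[bz'^{-1}]}\,\frac{\chi(b)}{\chi(z')} .
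\]
By~\eqref{eq:steps}, this says that the two new ratios are independent with law $\nu$.
\end{proof}

Realise the stationary polymer in the $N$-th network, and denote by $g^N_t$ the corresponding functions~\eqref{eq:hN} on $\R^k_\leq$.
By Donsker's theorem, the processes
\[
B^N_j(x):=\frac{\log U(\bar x,0)_{jj}^2}{\sigma N^{1/3}},\qquad 1\leq j\leq k,
\]
converge in law to $B$.
We couple the initial data with $B$, independently of $\cL$ and of the networks, so that this convergence is almost sure and locally uniform.
In Appendix~\ref{app:triangular} we prove:

\begin{proposition}
\label{prop:initial}
For every deterministic sequence $\bx_N\to\bx$, we have $g^N_0(\bx_N)=\Phi[B](\bx)+\oP$.
Moreover, for each $\lambda>0$, the variables $\sup_{\bx}\{g^N_0(\bx)-\lambda\sum_i|x_i|\}$ are tight.
\end{proposition}

\subsection{A stationary profile for the landscape}

Define
\[
g_t(\by):=\max_{\bx\in\R^k_\leq}\{\Phi[B](\bx)+\cL(\bx,0;\by,t)\}.
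\]
By (L1) and (L2), this is finite and continuous in $\by$.
The following stationarity is the zero temperature form of a result of Barraquand and Le Doussal~\cite{BLD}, and is closely related to the extended Busemann functions of Dauvergne and Vir\'ag~\cite{DV}.
We include a short proof.

\begin{proposition}
\label{prop:statL}
For $t>0$, the process $g_t-g_t(0^k)$ has the law of $\Phi[B]$.
The negative part of $g_t(0^k)$ is integrable, and $\E\,g_t(0^k)\geq0$.
\end{proposition}

\begin{proof}
Let $F_{R,t}(\by):=\cL(0^k,-R;\by,t)$.
By (L3) and scaling, $F_{R,0}-F_{R,0}(0^k)$ has the law of $\Phi$ applied to the functions $R^{1/3}(\cA_j(R^{-2/3}\,\cdot)-\cA_j(0))$.
Restricted to $[-R^{1/2},R^{1/2}]$, these functions are at total variation distance $o(1)$ from $B$ as $R\to\infty$.
Indeed, the conditional expectation of the density in (L3), given the paths on $[-\epsilon,\epsilon]$, tends to $1$ in $L^1$ as $\epsilon\to0$, by Blumenthal's zero-one law.

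By (L2), $F_{R,t}(\by)=\max_{\bx}\{F_{R,0}(\bx)+\cL(\bx,0;\by,t)\}$, and the two terms are independent.
The variable $R^{-1/3}(\max F_{R,0}-F_{R,0}(0^k))$ is finite with a law independent of $R$, while the second term decays quadratically in $\bx$.
So, with probability tending to one, the maximum may be restricted to $\max_i|x_i|\leq R^{1/2}$.
It follows that $F_{R,t}-F_{R,0}(0^k)$ converges to $g_t$ in finite-dimensional distributions.
On the other hand, $F_{R,t}-F_{R,t}(0^k)$ converges to $\Phi[B]$, by the first paragraph with $R+t$ in place of $R$.
This proves the first claim.

Since $g_t(0^k)\geq\cL(0^k,0;0^k,t)$, the mean $\mathsf m(t):=\E\,g_t(0^k)$ exists in $(-\infty,\infty]$ by (L3).
The first claim, (L1) and (L2) give $\mathsf m(2t)=2\,\mathsf m(t)$, whereas scaling gives $\mathsf m(2t)=2^{1/3}\mathsf m(t)$.
Hence $\mathsf m(t)\in\{0,\infty\}$.
\end{proof}

\subsection{Comparison of the two evolutions}

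\begin{proposition}
\label{prop:statconv}
For $t>0$ and $\by\in\R^k_\leq$, we have $g^N_t(\by)=g_t(\by)+\oP$.
\end{proposition}

\begin{proof}
By~\eqref{eq:variational} and Propositions~\ref{prop:lower} and~\ref{prop:initial}, applied at each rational $\bx$,
\begin{equation}
\label{eq:onesided}
g^N_t(\by)\geq g_t(\by)-\oP .
\end{equation}
We first prove equality at $\by=0^k$.
For $j\geq1$, set
\[
\Delta^N_j:=\frac{\log|Z(0,j\bar t)|-\log|Z(0,(j-1)\bar t)|+k\,\bar t\,\psi(\theta)}{\sigma N^{1/3}} .
\]
By Proposition~\ref{prop:burke}, this is a stationary sequence, and $\Delta^N_1=g^N_t(0^k)$.
Fix $\lambda>0$ and $J\geq1$.
By Proposition~\ref{prop:maxplus}, Corollary~\ref{cor:basic}(iv) and Proposition~\ref{prop:initial},
\begin{equation}
\label{eq:speed}
\sum_{j=1}^J\Delta^N_j\leq\xi_N+k\sup_x\{\lambda|x|+\cL_N(x,0;0,J\bar t/N)\}+\oP,
\end{equation}
where $\xi_N$ is tight and does not depend on $J$.
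By~\eqref{eq:onesided} and Lemma~\ref{lem:far}, $\Delta^N_1$ is tight, hence so is each $\Delta^N_j$.

Let $(\Delta^*,\Delta_1,\Delta_2,\dots)$ be a subsequential limit in law of $(g_t(0^k),\Delta^N_1,\Delta^N_2,\dots)$.
Then $(\Delta_j)$ is stationary and $\Delta_1\geq\Delta^*$ a.s.
By Birkhoff's theorem, $J^{-1}\sum_{j\leq J}\Delta_j$ converges a.s.\ to a limit in $(-\infty,\infty]$ with mean $\E\Delta_1$.
By~\eqref{eq:speed} and Lemma~\ref{lem:far}, this limit is at most $k\lambda^2t$ a.s., for every $\lambda>0$.
Using Proposition~\ref{prop:statL}, we obtain
\[
0\geq\E\Delta_1\geq\E\Delta^*\geq0 .
\]
Hence $\Delta_1=\Delta^*$ a.s., which proves the claim for $\by=0^k$.

For general $\by$, put $X_N:=g^N_t(\by)-g^N_t(0^k)$ and $X:=g_t(\by)-g_t(0^k)$.
We now know that $X_N\geq X-\oP$.
By Proposition~\ref{prop:burke} and (D4), $X_N$ has the law of $g^N_0(\by)$.
So $X_N$ converges in law to $X$, by Propositions~\ref{prop:initial} and~\ref{prop:statL}.
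Comparing the means of $\arctan X_N$ and $\arctan X$, we conclude that $X_N=X+\oP$.
\end{proof}

The stationary profile is independent of the network and can take any shape.
This allows us to isolate individual starting points, even random ones.

\begin{proposition}
\label{prop:upper}
Let $t>0$ and $\by\in\R^k_\leq$.
Let $\bx_N$ be a tight sequence of random points of $\R^k_\leq$, each a function of the $N$-th network.
Then
\[
\cL_N(\bx_N,0;\by,t)\leq\cL(\bx_N,0;\by,t)+\oP .
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:initial}, $g^N_0(\bx)-\Phi[B](\bx)$ tends to $0$ in probability, uniformly over deterministic $\bx$ in compact sets.
Since $\bx_N$ is tight and independent of the initial data, the same holds at $\bx=\bx_N$.
By~\eqref{eq:variational} and Proposition~\ref{prop:statconv},
\[
\Phi[B](\bx_N)+\cL_N(\bx_N,0;\by,t)\leq g_t(\by)+\oP .
\]
Let $(\bx,M,\cL,B)$ be a subsequential limit in law of $(\bx_N,\cL_N(\bx_N,0;\by,t),\cL,B)$, with $M\in[-\infty,\infty]$.
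We must show that $M\leq\cL(\bx,0;\by,t)$ a.s.
We know that $B$ is independent of $(\bx,M,\cL)$ and that, almost surely, the inequality
\begin{equation}
\label{eq:test}
M\leq\max_{\bz}\{\Phi[F](\bz)-\Phi[F](\bx)+\cL(\bz,0;\by,t)\}
\end{equation}
holds for $F=B$.

Condition on $(\bx,M,\cL)$.
Consider the space of continuous $F\colon\R\to\R^k$ with $F(0)=0$ and $F(z)=o(|z|)$, normed by $\sup_z|F(z)|/(1+|z|)$.
The law of $B$ has full support in this space.
The right-hand side of~\eqref{eq:test} is continuous on it, because $\cL(\bz,0;\by,t)$ decays quadratically in $\bz$.
Hence~\eqref{eq:test} holds for every $F$ in the space.
Adding constants to the $F_j$ does not affect~\eqref{eq:test}, so it holds for every bounded continuous $F$.

Let $\phi$ be the projection of $\R$ onto a compact interval containing all the $x_i$ in its interior, and take $F_j(z):=-K(\phi(z)-x_j)^2$.
Since $\phi$ maps patterns to patterns, \eqref{eq:quadratic} gives $\Phi[F](\bz)\leq-K\sum_i(\phi(z_i)-x_i)^2$ and $\Phi[F](\bx)=0$.
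Letting $K\to\infty$ in~\eqref{eq:test}, we obtain $M\leq\cL(\bx,0;\by,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Realise the polymer in the network, and fix $k$, $\by$ and $t$.
It suffices to show that $h^N_t(\by)=h_t(\by)+\oP$.

Since $\cL$ is continuous, the supremum defining $h_t(\by)$ can be restricted to a deterministic countable set of points $\bx$, chosen so that the pairs $(\bx,h_0(\bx))$ are dense in the finite part of the graph of $h_0$.
For each such $\bx$, take the sequence provided by (H2), and apply~\eqref{eq:variational} and Proposition~\ref{prop:lower}.
This gives $h^N_t(\by)\geq h_t(\by)-\oP$.

Conversely, let $\bx_N$ attain the maximum in~\eqref{eq:variational} with $s=0$.
By (H1), Corollary~\ref{cor:basic}(iv) and Lemma~\ref{lem:far} with $\lambda=C_0+1$, there are tight variables $\xi_N$ such that
\[
h^N_0(\bx)+\cL_N(\bx,0;\by,t)\leq\xi_N-\sum_i|x_i|\qquad\text{for all }\bx .
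\]
Together with the lower bound, this shows that $\bx_N$ is tight.
By Proposition~\ref{prop:upper},
\[
h^N_t(\by)\leq h^N_0(\bx_N)+\cL(\bx_N,0;\by,t)+\oP .
\]
By (H2) and the continuity of $\cL$, the maximum of $h^N_0+\cL(\cdot,0;\by,t)$ over any compact set has upper limit at most $h_t(\by)$.
Hence $h^N_t(\by)\leq h_t(\by)+\oP$.
\end{proof}

\appendix

\section{Polynomials of random frames}
\label{app:frames}

The Carbery-Wright inequality~\cite{CW} states that, for a nonzero polynomial $p$ of degree at most $n$ in any number of independent Gaussian variables,
\begin{equation}
\label{eq:CW}
\Prob\big(|p|\leq\epsilon\,(\E p^2)^{1/2}\big)\leq Cn\,\epsilon^{1/n},\qquad\epsilon>0,
\end{equation}
with $C$ an absolute constant.
In particular, $\E\log|p|\geq\log\E|p|-C_n$.
We need an analogue for orthonormal frames, again with no dependence on the dimension.

\begin{lemma}
\label{lem:frames}
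Let $q>k$.
Let $p$ be a polynomial of degree at most $2k$ in the entries of at most $k$ independent uniformly distributed orthonormal $k$-frames of $\R^q$, and suppose that $p\geq0$ a.s.
Then $\E\log p\geq\log\E p-C_k$, where $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Consider first a polynomial $p\geq0$ of degree at most $2k$ in one vector $\xi$, uniform on the unit sphere of a space of dimension at least $2$.
Sample $\xi$ by choosing a uniform great circle and then a uniform point on it.
On the circle, $p$ is the modulus of a complex polynomial of degree at most $4k$.
By Jensen's formula, applied to each linear factor, the average of $\log p$ over the circle is at least the logarithm of its maximum minus $4k\log2$.
Hence
\[
\E\log p(\xi)\geq\E\log p_0(\xi)-4k\log2,\qquad p_0(\xi):=\tfrac12\big(p(\xi)+p(-\xi)\big).
\]

On the sphere, $p_0$ coincides with a homogeneous polynomial $\tilde p$ of degree $2k$.
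If $\zeta$ is a standard Gaussian vector, then $\tilde p(\zeta)=\|\zeta\|^{2k}p_0(\zeta/\|\zeta\|)$ is a product of independent factors.
The quantity $\log\E X-\E\log X$ is nonnegative and additive over independent factors.
So its value for $p_0(\xi)$ is at most its value for $\tilde p(\zeta)$, which is bounded by~\eqref{eq:CW}.
Since $\E p_0=\E p$, the claim holds in this case.

In general, integrate out the vectors of the frames one at a time.
Given the preceding vectors $\xi_1,\dots,\xi_{j-1}$ of its frame, $\xi_j$ is uniform on the unit sphere of their orthogonal complement, which has dimension at least $2$.
Its odd moments vanish, and its moments of order $2i$ are polynomials of degree $i$ in the entries of $I-\sum_{l<j}\xi_l\xi_l^\top$.
So integrating out $\xi_j$ leaves a nonnegative polynomial of degree at most $2k$ in the remaining vectors.
The lemma follows from at most $k^2$ applications of the first case.
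\end{proof}

\section{Products of triangular matrices}
\label{app:triangular}

Here we prove Proposition~\ref{prop:initial}.
Write $U(x):=U(x,0)$ and $S_j(x):=\log U(x)_{jj}^2$ for even $x$.
The $S_j$ are independent centred random walks with finite variance.
The matrices $A_x$ in~\eqref{eq:walk} and their inverses have a finite moment of some positive order.
By the Borel-Cantelli lemma, there is a random variable $\xi$, with a law independent of $N$, such that
\begin{equation}
\label{eq:entries}
\log\|A_x\|,\ \log\|A_x^{-1}\|\leq\xi\log(2+|x|)\qquad\text{for all }x.
\end{equation}

Consider the directed graph with vertices $(x,j)$, for $x$ even and $1\leq j\leq k$, and with an edge of weight $(A_x)_{ij}$ from $(x,j)$ to $(x+2,i)$ whenever $i\leq j$.
We call $j$ the \emph{line} of the vertex.
For $a\leq x$, the $(i,j)$ entry of $U(x)U(a)^{-1}$ is the total weight of the paths from $(a,j)$ to $(x,i)$.

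\begin{proof}[Proof of Proposition~\ref{prop:initial}]
\emph{Growth.}
A path changes line fewer than $k$ times, and the weight of a stretch along line $j$ is the exponential of half an increment of $S_j$.
Using~\eqref{eq:entries}, and the matrices $A_x^{-1}$ when $x<0$, we find
\[
\log\|U(x)\|\leq C\max_j\max_{|x'|\leq|x|}|S_j(x')|+C(1+\xi)\log(2+|x|).
\]
By (D2), $D(\bx,0)\leq C\prod_i\|U(x_i)\|^2$.
The tightness claim now follows from Kolmogorov's maximal inequality on dyadic intervals.

\emph{Upper bound.}
Let $a:=\bar x_{N,1}$.
By (D1), $D(\bar\bx_N,0)$ is a sum of boundedly many squared determinants, each formed from rows $i_l$ of $U(\bar x_{N,l})$, $1\leq l\leq k$.
By the Lindstr\"om-Gessel-Viennot lemma, such a determinant is $|U(a)|$ times a signed sum over families of vertex-disjoint paths from $(a,1),\dots,(a,k)$ to the vertices $(\bar x_{N,l},i_l)$.
The number of families is polynomial in $N$.

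Given a family, let $n_j(x)$ be the number of its paths that are present at abscissa $x$ on a line $\geq j$.
This is nonincreasing in $x\geq a$, so $n_j(x)=\#\{i:z^j_i\geq x\}$ for some $z^j_1\leq\dots\leq z^j_{k-j+1}$.
By disjointness, $n_j-n_{j+1}\in\{0,1\}$ is the indicator that line $j$ is occupied.
Hence $(z^j_i)$ is a pattern with top row $\bar\bx_N$.

At most $k^2$ steps involve a path that changes line or ends.
Every other step contributes the product of the $(A_x)_{jj}$ over the occupied lines.
By~\eqref{eq:entries}, the logarithm of the square of $|U(a)|$ times the weight of the family is therefore at most
\begin{equation}
\label{eq:value}
\sum_j\Big(\sum_iS_j(z^j_i)-\sum_iS_j(z^{j+1}_i)\Big)+C(1+\xi)\log N .
\end{equation}
Since $B^N\to B$ locally uniformly, we obtain $g^N_0(\bx_N)\leq\Phi[B](\bx)+\oP$.

\emph{Lower bound.}
Choose a pattern of even integers with top row $\bar\bx_N$ which, after rescaling, converges to a maximiser in the definition of $\Phi[B](\bx)$.
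It can be chosen as a function of $B$.
Add $2i$ to its entry $z^j_i$, so that $z^j_i\leq z^{j+1}_i<z^j_{i+1}$.
This moves the top row by a bounded amount.
By~\eqref{eq:walk}, \eqref{eq:entries} and (D2), the move changes $\log D$ by at most $C(1+\xi)\log N$.

Let $p$ be the determinant formed from the first rows of $U(z^1_1),\dots,U(z^1_k)$, so that $D\geq p^2$ for the new top row, by (D1).
Condition on $B$ and on the diagonal entries of all the $P_x$ and $Q_x$.
We may take the off-diagonal entries to be independent of these, so $p$ becomes a polynomial in independent Gaussian variables.
Since $(A_x)_{ij}$ has degree at most $j-i$, the path expansion shows that $p$ has degree at most $k(k-1)/2$.

Consider the monomial
\[
\prod_{j=2}^k\prod_{i=1}^{k-j+1}(Q_{z^j_i})_{j-1,j},
\]
which consists of $k(k-1)/2$ distinct variables.
To find its coefficient in $p$, set all other Gaussian variables to zero.
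The matrices $A_x$ are then bidiagonal, and exactly one family of disjoint paths contributes: the one that moves from line $j$ to line $j-1$ just after each abscissa $z^j_i$.
Hence the logarithm of the squared coefficient equals the sum in~\eqref{eq:value}, up to an error that is $o(N^{1/3})$ in probability.

This monomial is orthogonal in $L^2$ to every other monomial of degree at most $k(k-1)/2$.
So the conditional mean of $p^2$ is at least $c$ times the squared coefficient.
By~\eqref{eq:CW}, we conclude that $g^N_0(\bx_N)\geq\Phi[B](\bx)-\oP$.
\end{proof}

\end{document}
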